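\documentclass[11pt,twoside,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ch}{Ch}

\title[Uniform measures for generic metrics]{Uniform measures and the density problem for generic metrics on Carnot groups}
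\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for a generic smooth homogeneous metric on an arbitrary Carnot group, every uniform measure is a left translate of a Haar measure on a homogeneous subgroup. The same holds for a generic norm on $\R^n$. It follows that for such metrics a measure with positive and finite $s$-density exists only when $s$ is an integer, and that its tangent measures are flat almost everywhere. The proof combines local perturbations of the unit ball with a unique continuation property of the measure of balls.
\end{abstract}

\maketitle

\section{Introduction and Notation}\label{sec:intro}

The $s$-density of a Radon measure $\mu$ at a point $x$ of a metric space is
$$\Theta^s(\mu,x)=\lim_{r\to0}\frac{\mu(B(x,r))}{r^s},$$
whenever the limit exists. Suppose that it is positive and finite $\mu$-almost everywhere. In Euclidean space, Marstrand \cite{Mar} proved that $s$ must then be an integer, and Preiss \cite{Pre} proved that $\mu$ has flat tangent measures and is rectifiable. The \emph{density problem} asks what remains of these theorems for other metrics. By a blow-up argument it leads to the following class of measures.

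\begin{definition}
Let $s>0$. A nonzero Radon measure $\mu$ is \emph{$s$-uniform} if there is $c>0$ such that $\mu(B(x,r))=c\,r^s$ for all $x\in\supp\mu$ and $r>0$.
\end{definition}

The main difficulty in the theorem of Preiss is that uniform measures need not be flat. The light cone in $\R^4$ carries a $3$-uniform measure \cite{KoP}, and further examples were found by Nimer \cite{Nim}. Euclidean uniform measures have not been classified in general.

For other norms on $\R^n$ the density problem is discussed in \cite{DL}. Lorent \cite{Lor} studied polytope norms, and Del Nin and Merlo \cite{DM} proved Marstrand's theorem for all norms in the plane. Chousionis and Tyson \cite{CT} proved it for the Kor\'anyi metric on the Heisenberg group $\hn$, and asked whether it holds for other metrics on $\hn$ and on more general Carnot groups. For the Kor\'anyi metric, Merlo \cite{Me1}, \cite{Me2} then obtained the theorem of Preiss in codimension one, and the results of \cite{CMT} and \cite{Me1} show that all uniform measures in $\mathbb{H}^1$ are flat. See also \cite{AM}, and \cite{MMP} for the parabolic space. These results on the Kor\'anyi metric use the fact that a power of the norm is a polynomial. In this paper we determine all uniform measures, in every dimension and every Carnot group, for all smooth metrics outside a meagre set.

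We now fix our notation. A Carnot group $\G$ of step $\iota$ is identified, by exponential coordinates, with its stratified Lie algebra $V_1\oplus\dots\oplus V_\iota$. Thus $0$ is the neutral element and $x^{-1}=-x$. The abelian group $\R^n$ is included. For $\tau\in\R$, the dilation $\delta_\tau$ acts on $V_j$ as multiplication by $\tau^j$. A \emph{cone} is a set invariant under $\delta_r$ for all $r>0$. A \emph{homogeneous subgroup} is a closed subgroup $L$ which is a cone. It is a graded subalgebra, and its Hausdorff dimension is $\dim_HL=\sum_j j\dim(L\cap V_j)$. We put $Q=\dim_H\G$. A measure is \emph{flat} if it is a left translate of a Haar measure on a homogeneous subgroup.

A \emph{homogeneous norm} is a continuous function $N$ on $\G$, positive away from $0$, such that
$$N(\delta_rx)=rN(x)\ \ (r>0),\qquad N(x^{-1})=N(x),\qquad N(x\cdot y)\le N(x)+N(y).$$
It defines the left invariant metric $N(x^{-1}\cdot y)$, whose closed balls we denote by $B_N(x,r)$. Let $\cN$ be the set of homogeneous norms of class $C^\infty$ on $\G\setminus\{0\}$, with the topology of $C^\infty$ convergence on compact subsets of $\G\setminus\{0\}$. This space is nonempty \cite{HS} and completely metrizable. Every flat measure of positive dimension is uniform for every homogeneous norm. Our main result says that generically there are no other uniform measures.

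\begin{theorem}\label{main}
Let $\G$ be a Carnot group. The norms $N\in\cN$ for which every uniform measure is flat form a dense $G_\delta$ subset of $\cN$.
\end{theorem}

To our knowledge this is new even for $\G=\R^n$. It has the following consequence for the density problem.

\begin{theorem}\label{density}
Let $N$ belong to the dense $G_\delta$ set of Theorem \ref{main}, let $s>0$, and let $\mu$ be a Radon measure on $\G$. Suppose that $\Theta^s(\mu,\cdot)$, computed with respect to $N$, exists and is positive and finite on a set $E$ of positive $\mu$ measure. Then $s$ is an integer, and at $\mu$-a.e.\ point of $E$ all tangent measures of $\mu$ are flat.
\end{theorem}

\begin{proof}
By the theorems of Egorov and Lusin, $\mu$-almost all of $E$ is covered by countably many compact sets on which $r^{-s}\mu(B_N(x,r))$ converges uniformly to a continuous limit. At each point of $\mu$-density one of such a set, tangent measures exist and are $s$-uniform. This is the standard argument of \cite[Lemma 14.7]{Mat} and \cite[Section 3]{CT}, which applies to any homogeneous norm. By Theorem \ref{main} these tangent measures are flat, so $s=\dim_HL$ for a homogeneous subgroup $L$.
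\end{proof}

Suppose that $E$ has full measure. If $\G=\R^n$, the Marstrand--Mattila criterion \cite[Chapter 16]{Mat} then shows that $\mu$ is rectifiable. If $s=Q-1$, Merlo's criterion \cite{Me2} shows, in any Carnot group, that $\mu$-almost all of $\G$ is covered by countably many $C^1_\G$ hypersurfaces.

As in the work of Kirchheim and Preiss \cite{KiP} and in \cite{CT}, we study potentials of a uniform measure which vanish on its support. For a smooth norm these potentials need not be analytic. In Section \ref{sec:uc} we find a substitute for analyticity, valid for generic norms: if the potentials vanish to infinite order along a curve, then an intersection of the support with a pair of opposite rays persists when their vertex slides along the curve. The use of analytic wave front sets there follows an idea of Boman and Quinto \cite{BQ}. In Section \ref{sec:curved} we deduce that the support is a manifold on a dense open subset, and we show that this manifold is generically flat. In Section \ref{sec:proof} we prove that a flat piece extends to the whole support. Category arguments in spaces of norms have been used for a comparable purpose in the unit distance problem \cite{Mou}, \cite{ABS}.

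\section{Homogeneous norms and subgroups}\label{sec:prelim}

\subsection{Perturbations of homogeneous norms}

Fix a scalar product on $\G$ for which the layers are orthogonal. By the Baker--Campbell--Hausdorff formula we may scale it so that
\begin{equation}\label{bch}
|x\cdot y-x-y|\le\tfrac1{10}|x\wedge y|\qquad\text{for }|x|,|y|\le1.
\end{equation}
Let $\Sph$ be the Euclidean unit sphere, and define $\rho$ by $\rho(\delta_ru)=r$ for $u\in\Sph$, $r\ge0$. This is the norm of Hebisch and Sikora \cite{HS}. It is real analytic away from $0$. We call a homogeneous function \emph{analytic} if it has this property.

Let $\cA$ be the Fr\'echet space of smooth even functions $\psi$ on $\G\setminus\{0\}$, homogeneous of degree one, such that $d\psi_x$ vanishes on $V_2\oplus\dots\oplus V_\iota$ for all $x\in V_1\setminus\{0\}$. Any open symmetric cone containing a point $u\in\Sph$ supports some $\psi\in\cA$ with $\psi\ge0$ and $\psi(u)>0$. Indeed, on $\Sph$ one can take a sum of small Euclidean radial bumps about $u$ and $-u$.

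\begin{lemma}\label{norms}
We have $\cN\subset\cA$, the interior of $\cN$ in $\cA$ is dense in $\cN$, and analytic functions are dense in $\cA$.
\end{lemma}

\begin{proof}
Let $x,y\in\Sph$, $a,b\ge0$, $a+b=1$, and $z=\delta_ax\cdot\delta_by$. A function $\psi$ which is homogeneous of degree one satisfies the triangle inequality exactly when
$$\Delta_\psi=\psi(z)-a\psi(x)-b\psi(y)$$
is always nonpositive. Write $x=x_1+x'$, where $x_1$ is the component in $V_1$, and put $e^2=|x_1-y_1|^2+|x'|^2+|y'|^2$. Then $\Delta_\psi=0$ when $abe=0$.

If $N\in\cN$, then $\Delta_N$ is maximal when $e=0$. Differentiate in $y$ in a direction $Z\in V_j$, $j\ge2$. If $dN_x$ vanishes on the layers above $V_j$, we get $(b^j-b)\,dN_x(Z)=0$. Downward induction on $j$ gives $N\in\cA$.

Next write $\delta_ax=ap$ and $\delta_by=bq$. Then $|p|^2\le1-b|x'|^2$ and $|q|^2\le1-a|y'|^2$, so
$$|ap+bq|^2=a|p|^2+b|q|^2-ab|p-q|^2\le1-abe^2.$$
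The vector $z-ap-bq$ has no component in $V_1$, and by \eqref{bch} its length is at most $abe/5$. Also $|(ap+bq)'|\le e$. Hence $|z|^2\le1-abe^2/2$, and since $\rho(z)\le|z|^{1/\iota}$,
$$\Delta_\rho\le-\frac{abe^2}{4\iota}.$$
On the other hand, let $\psi\in\cA$. Where $z\neq0$, the function $\Delta_\psi/(ab)$ is smooth, and it vanishes together with its first derivatives on $\{e=0\}$. Where $|z|\le1/2$, the quantity $abe^2$ is bounded below. Therefore $|\Delta_\psi|\le C\|\psi\|_{C^3(\Sph)}\,abe^2$. It follows that $N+\ve\rho$ is an interior point of $\cN$ for all $N\in\cN$ and $\ve>0$.

Finally, given $\psi\in\cA$, multiply it by a Euclidean radial cutoff vanishing near $0$. Approximate the product in $C^\infty$ on the Euclidean unit ball by even polynomials $P$. The restrictions to $\Sph$ of $P(x)-dP_{x_1}(x')$ extend to analytic elements of $\cA$ which approximate $\psi$.
\end{proof}

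\subsection{Families of uniform measures}

Let $\cU$ be the set of pairs $(N,\mu)$ where $N\in\cN$, $0\in\supp\mu$, and $\mu(B_N(x,r))=r^s$ for some $s\ge0$ and all $x\in\supp\mu$, $r>0$. Necessarily $s\le Q$. The case $s=0$ is the Dirac mass, which is flat and is included only for compactness. \emph{Throughout, $s$ denotes the exponent and $M$ the support of the measure $\mu$ under consideration.} For $z\in M$ we put
$$\mu_{z,r}(E)=r^{-s}\mu(z\cdot\delta_rE),$$
and we call weak limits of $\mu_{z,r_j}$, $r_j\to0$, \emph{blow-ups} of $\mu$ at $z$.

With weak convergence of measures, $\cU$ is a separable metrizable space. Suppose that $(N_j,\mu_j)\in\cU$ and that $N_j$ converges locally uniformly to a homogeneous norm $N$. Then a subsequence of $\mu_j$ converges to a measure with the same normalization for $N$. By the lower mass bound, the supports converge locally in the Hausdorff sense. In particular, for a compact metric space $K$ the projection $\pi:\cU\times K\to\cN$ is proper, and so maps closed sets to closed sets. The Lindel\"of property gives the following criterion.

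\begin{lemma}\label{baire}
Let $\cO\subset\cN$ be open, let $\cX$ be closed in $\pi^{-1}(\cO)$, and let $\cY\subset\cX$. If every point of $\cY$ has a closed neighborhood $\cW$ in $\cX$ such that $\pi(\cW)$ has empty interior, then $\pi(\cY)$ is meagre.
\end{lemma}

\subsection{Homogeneous subgroups}

\begin{lemma}\label{mass}
Let $(N,\mu)\in\cU$, $x\in M$, and let $L$ be a homogeneous subgroup with $\dim_HL=s$. Let $\lambda$ be the flat measure on $xL$ with $\lambda(B_N(x,r))=r^s$, and let $B$ be an open $N$-ball centered at $x$. If one of the sets $M\cap B$, $xL\cap B$ contains the other, then $\mu=\lambda$ on $B$.
\end{lemma}

\begin{proof}
On $F=M\cap xL$ both measures are comparable to $\cH^s$. At almost every $y\in F$, Lebesgue's density theorem shows that $\mu(F\cap B_N(y,r))$ and $\lambda(F\cap B_N(y,r))$ are both asymptotic to $r^s$. Thus $\mu=\lambda$ on $F$. So one of the measures dominates the other on $B$, and they give $B$ the same mass.
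\end{proof}

\begin{lemma}\label{half}
Let $F$ be a nonempty proper closed subset of a homogeneous subgroup $L$. There are $z\in F$, an integer $j\geq 1$, and a nonzero linear homomorphism $\ell:L\to\R$, homogeneous of degree $j$, such that
$$\ell(z^{-1}x)\le C\rho(z^{-1}x)^{j+1}\qquad\text{for all $x\in F$ near $z$.}$$
In particular, every limit of the sets $\delta_{1/r}(z^{-1}F)$ as $r\to0$ lies in $\{\ell\le0\}$.
\end{lemma}

\begin{proof}
Consider the normal covectors to Euclidean balls in $L\setminus F$ at points where they touch $F$, and move them to the origin by left translation. Let $j$ be the least integer such that one of these covectors, say $\eta$, is nonzero on $L\cap V_j$. We may assume that the corresponding point is $z=0$, so that $\eta(x)\le C|x|^2$ for $x\in F$ near $0$.

By Bony's theorem \cite{Bon}, a closed set is invariant under the flow of any smooth vector field which is annihilated by all such covectors. Hence $F\cdot H=F$, where $H$ is the subgroup generated by the layers of $L$ of degree less than $j$. In particular $H\subset F$, so $\eta$ vanishes on $H$. Let $\ell(x)=\eta(x_j)$, where $x_j$ is the component in $V_j$. Since $[L,L]\cap V_j\subset H$, this is a homomorphism, and it vanishes on $H$.

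Let $H'$ be a graded linear complement of $H$ in $L$. It meets only layers of degree at least $j$. Every $x\in L$ can be written as $a\cdot h$ with $a\in H'$, $h\in H$ and $\rho(a)\le C\rho(x)$. If $x\in F$ is near $0$, then $a\in F$ and
$$\ell(x)=\ell(a)\le\eta(a)+C\rho(a)^{j+1}\le C\rho(a)^{2j}+C\rho(a)^{j+1}.\qedhere$$
\end{proof}

\section{Potentials of uniform measures and unique continuation}\label{sec:uc}

From now on we fix a set $\cO\subset\cN$, open in $\cA$, on which $N$ and $1/N$ are bounded in $C^1(\Sph)$. A statement holds for \emph{generic} $N$ if it holds outside a meagre subset of $\cO$.

For $(N,\mu)\in\cU$ and $\vp\in C_c^\infty(0,\infty)$ we define the \emph{potential}
$$P_\vp(x)=\int_0^\infty\vp(r)\bigl(\mu(B_N(x,r))-r^s\bigr)\,dr,\qquad x\in\G.$$
It vanishes on $M$. Up to a constant it equals $\int\Phi(N(x^{-1}y))\,d\mu(y)$, where $\Phi(t)=\int_t^\infty\vp$ is constant near $0$. Hence $P_\vp$ is smooth, and it depends continuously on $(N,\mu)$ in $C^\infty_{\rm loc}(\G)$.

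\begin{lemma}\label{holmgren}
There are constants $\Lambda>0$ and $0<c_0\le1/(4\Lambda)$, depending only on $\cO$, with the following property. Let $N\in\cO$ be analytic, let $\mu$ be any Radon measure, $s\ge0$, $v\in\Sph$, and
$$U(\tau,r)=\mu(B_N(\delta_\tau v,r))-r^s.$$
Let $|\tau_0|,|\tau_1|\le c_0$ and $\Lambda|\tau_1-\tau_0|<\ve\le1/2$. Suppose that $\int\vp(r)U(\tau,r)\,dr$ vanishes to infinite order at $\tau=\tau_0$ for every $\vp\in C_c^\infty(1-\ve,1+\ve)$. Then $U=0$ a.e.\ in a neighborhood of $(\tau_1,1)$.
\end{lemma}

\begin{proof}
Take $c_0$ so small that $N(\delta_\tau v)\le1/8$ for $|\tau|\le2c_0$. In the rectangle $|\tau|<2c_0$, $1/2<r<2$, the function $U$ differs by an analytic function from $\mu\{y\in K:g_y(\tau)\le r\}$, where
$$K=\{1/4<N\le3\},\qquad g_y(\tau)=N((\delta_\tau v)^{-1}y).$$
Choose $\Lambda$, depending only on $\cO$, with $|g_y'|\le\Lambda/2$, and decrease $c_0$ if necessary. The functions $g_y$, $y\in K$, extend holomorphically to a common complex neighborhood of $[-2c_0,2c_0]$ on which $|\operatorname{Im}g_y(\tau)|\le\Lambda|\operatorname{Im}\tau|$. Therefore
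$$\frac1{2\pi i}\int_K\log(g_y(\tau)-\zeta)\,d\mu(y)$$
is holomorphic in the two wedges $\pm\operatorname{Im}\zeta>\Lambda|\operatorname{Im}\tau|$. The difference of its boundary values is, up to sign, $\mu\{y\in K:g_y(\tau)\le r\}$. By \cite[Theorem 8.4.8]{Hor}, every covector $\alpha\,d\tau+\beta\,dr$ in the analytic wave front set $WF_A(U)$ satisfies $|\alpha|\le\Lambda|\beta|$.

We use two uniqueness theorems. The first is due to Boman \cite{Bom}: if the conormal bundle of an analytic submanifold misses $WF_A(U)$, and all derivatives of $U$ restrict to zero on the submanifold, then $U$ vanishes near it. Thus $U=0$ near $\{\tau_0\}\times(1-\ve,1+\ve)$. The second is the microlocal form of Holmgren's theorem \cite[Theorem 8.5.6]{Hor}: if a smooth hypersurface touches $\supp U$ from one side, then its conormal at the point of contact belongs to $WF_A(U)$.

Choose $h\in C_c^\infty(1-\ve,1+\ve)$ with $h(1)=\tau_1-\tau_0$, $|h'|<1/\Lambda$, and values between $0$ and $h(1)$. The conormals of the curves $\tau=\tau_0+th(r)$, $0\le t\le1$, miss $WF_A(U)$. Hence there is no first $t$ for which such a curve meets $\supp U$, and $(\tau_1,1)\notin\supp U$.
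\end{proof}

\begin{definition}
Let $(N,\mu)\in\cU$, $N\in\cO$, $z\in M$ and $v\in\Sph$. We say that $\mu$ is \emph{stationary at $z$ along $v$} if, for every $\vp$, the function $\tau\mapsto P_\vp(z\cdot\delta_\tau v)$ vanishes to infinite order at $0$. We say that $\mu$ is \emph{lacunary at $z$ along $v$} if
$$P_\vp(z\cdot\delta_\tau v)=0\qquad\text{whenever }\supp\vp\subset(|\tau|/c_0,\infty).$$
Either property holds \emph{along a homogeneous subgroup $L$} if it holds along every $v\in L\cap\Sph$.
\end{definition}

Lacunary implies stationary. Both conditions are closed in $(N,\mu,z,v)$, and both pass to blow-ups at $z$. By Lemma \ref{holmgren} and scaling, they are equivalent when $N$ is analytic. Since $c_0$ is uniform on $\cO$, we obtain the following principle.

\begin{lemma}\label{transfer}
Let $\cW\subset\pi^{-1}(\cO)$ be closed. For every $N$ in the interior of $\pi(\cW)$ there is a sequence in $\cW$, converging to a point above $N$, whose measures are lacunary wherever they are stationary.
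\end{lemma}

\begin{proof}
Approximate $N$ by analytic norms, using Lemma \ref{norms}, and recall that $\pi$ is proper.
\end{proof}

We can now state the substitute for analyticity.

\begin{proposition}\label{slide}
A generic $N\in\cO$ has the following \emph{sliding property}. Let $(N,\mu)\in\cU$ be stationary at $0$ along $v$. Let $|\tau_0|,|\tau_1|\le c_0/4$ and $N(u)=1$. If $\delta_{\tau_1}v\cdot u\in M$, then $M$ meets the set
\begin{equation}\label{segments}
\bigl\{\delta_{\tau_0}v\cdot\delta_r(\pm u):\ |r-1|\le2\Lambda|\tau_1-\tau_0|\bigr\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cX$ be the closed set of tuples $(N,\mu,v,\tau_0,\tau_1,u)$ which satisfy the hypotheses. Fix a tuple for which the conclusion fails. Then $\tau_0\ne\tau_1$. Since \eqref{segments} is compact, there are a closed symmetric cone $\Gamma$, a nonnegative $\psi\in\cA$ supported in $\Gamma$, and a closed neighborhood $\cW$ of the tuple with the following properties. On $\cW$ the quantity $|\tau_1-\tau_0|$ is bounded below, $\psi(u)>0$, and
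\begin{equation}\label{miss}
(\delta_{\tau_0}v)^{-1}M\ \text{ misses }\ \Gamma\cap\{|N-1|\le2\Lambda|\tau_1-\tau_0|\}.
\end{equation}
By Lemma \ref{baire} it suffices to show that $\pi(\cW)$ has empty interior.

Otherwise its interior contains an analytic norm $N$, and also $N'=N+t\psi$ for all small $t>0$. By Lemma \ref{transfer} there is a tuple $(N',\mu,v,\tau_0,\tau_1,u)\in\cW$ in which $\mu$ is lacunary at $0$ along $v$. Thus
$$\mu(B_{N'}(\delta_\tau v,r))=r^s\qquad\text{for }|\tau|<c_0r.$$
For these $\tau$ and $r$, the function $U$ of Lemma \ref{holmgren}, formed with the analytic norm $N$, is
$$U(\tau,r)=\mu\bigl(B_N(\delta_\tau v,r)\setminus B_{N'}(\delta_\tau v,r)\bigr).$$
Put $\ve=\frac32\Lambda|\tau_1-\tau_0|$. If $t$ is small, \eqref{miss} shows that $U=0$ near $\{\tau_0\}\times(1-\ve,1+\ve)$. By Lemma \ref{holmgren}, $U=0$ a.e.\ near $(\tau_1,1)$. However $N(u)<N'(u)=1$ and $\delta_{\tau_1}v\cdot u\in M$. So $U>0$ in a neighborhood of $(\tau_1,r)$ whenever $N(u)<r<1$. This is a contradiction.
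\end{proof}

We shall use the sliding property through two corollaries.

\begin{corollary}\label{rigid}
Let $N$ have the sliding property, and let $(N,\mu)\in\cU$ with $s>0$. Suppose that $M$ lies in a homogeneous subgroup $L$, and that $\mu$ is stationary along $L$ at every point of $M$. Then $M=L$.
\end{corollary}

\begin{proof}
Otherwise take $z$ and $\ell$ from Lemma \ref{half}, with $F=M$. Let $D$ be the union of the supports of all blow-ups of $\mu$ at $z$. It is a closed cone in $\{\ell\le0\}$, and $D\neq\{0\}$. Each blow-up is stationary at $0$ along $L$.

Suppose that $u\in D$, $N(u)=1$ and $\ell(u)=0$. Take $\tau_1=0$, and $v\in L\cap\Sph$ and $\tau_0$ with $\ell(\delta_{\tau_0}v)>0$. Then $\ell>0$ on the set \eqref{segments}, contrary to the sliding property. Thus $D\setminus\{0\}\subset\{\ell<0\}$.

Now let $y\in D\setminus\{0\}$, and let $g\in L$ be small. After rescaling, the sliding property with $\tau_0=0$ gives $g^{-1}y\in D\cup(-D)$. Since $\ell(g^{-1}y)<0$, we get $g^{-1}y\in D$. So $D\setminus\{0\}$ is open and closed in the half-space $\{\ell<0\}$, and equals it. As $D$ is closed, $\ker\ell=\{0\}$.

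Thus $L$ is a line, and a blow-up $\nu$ is supported on a half-line. Its support is the whole half-line, because $\nu(B_N(0,r))$ is strictly increasing. But then $\nu(B_N(y,r))>\nu(B_N(0,r))$ for $y\in\supp\nu$ with $N(y)=r$, which is impossible.
\end{proof}

\begin{corollary}\label{nodir}
Let $N$ have the sliding property, let $(N,\mu)\in\cU$, and let $L$ be a homogeneous subgroup with $\dim_HL=s$. Suppose that $M$ contains $\{x\in L:\ell(x)>0\}$ for a nonzero homogeneous linear function $\ell$ on $L$. If $\mu$ is stationary at $0$ along $v$, then $v\in L$.
\end{corollary}

\begin{proof}
There is $u\in L$, with $N(u)=1$ and $\ell(u)>0$, such that $M$ is contained in $L$ near both $u$ and $-u$. Near $u$ this always holds, by Lemma \ref{mass}. Moreover, either we can choose $u$ with $-u\notin M$, or $M\supset L$, in which case $M=L$ by the same lemma.

Take $\tau_1=0$ and $\tau_0>0$ small. If $v\notin L$, the set \eqref{segments} is disjoint from $L$ and close to $\{u,-u\}$. It therefore misses $M$, contrary to the sliding property.
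\end{proof}

\section{Differential geometry of the support}\label{sec:curved}

\subsection{Smooth pieces}

Let $X_1,\dots,X_n$ be an orthonormal basis of $\G$ with $X_i\in V_{w_i}$. We also regard the $X_i$ as left invariant vector fields. Fix a countable family of test functions which contains a dense subset of $C_c^\infty(0,r)$ for each $r>0$. An \emph{expression} is a polynomial with integer coefficients in finitely many functions $X_{i_1}\cdots X_{i_q}P_\vp$, where $q\ge0$ and $\vp$ is in this family.

A \emph{pattern} consists of a Euclidean open ball $\Omega$ with rational center and radius, a tuple $f=(f_1,\dots,f_k)$ of expressions, and a set $J\subset\{1,\dots,n\}$ with $k\ge0$ elements. A pair $(N,\mu)\in\cU$ \emph{fits} the pattern if
\begin{itemize}
\item[(i)] $M\cap\Omega=\{f=0\}\cap\Omega$;
\item[(ii)] $|\det(X_pf)_{p\in J}|\ge1$ on $\Omega$;
\item[(iii)] the vector fields
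\begin{equation}\label{fields}
Y_i=X_i+\sum_{p\in J}c_{ip}X_p,\qquad i\notin J,
\end{equation}
determined by $Y_if=0$, satisfy $c_{ip}=0$ on $M\cap\Omega$ whenever $w_p>w_i$.
\end{itemize}
There are countably many patterns. The pairs which fit a given pattern form a closed set. On that set the manifold $M\cap\Omega$ depends continuously on $(N,\mu)$, in the sense of smooth convergence on compact subsets of $\Omega$.

Write $\G=A\oplus A'$, where $A$ is spanned by the $X_i$ with $i\notin J$, and $A'$ by the others. Define
$$C(z)a=\sum_{i\notin J}\ \sum_{p\in J,\ w_p=w_i}a_i\,c_{ip}(z)X_p,\qquad L_z=\{a+C(z)a:a\in A\}.$$

\begin{proposition}\label{pieces}
Let $N$ have the sliding property, and let $(N,\mu)\in\cU$ with $s>0$. Let $\Omega_0$ be an open set meeting $M$, and let $r_1>0$. Then $(N,\mu)$ fits a pattern whose ball lies in $\Omega_0$ and meets $M$, and whose test functions are supported in $(0,r_1)$.
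\end{proposition}

\begin{proof}
We use only expressions whose test functions are supported in $(0,r_1)$. Choose an open set $\Omega\subset\Omega_0$ meeting $M$, and expressions $f_1,\dots,f_k$ which vanish on $M\cap\Omega$ and have independent differentials on $\Omega$, with $k$ as large as possible. Let $\Sigma=\{f=0\}\cap\Omega$.

For each $w$ consider the rank of the vectors $X_if$, $w_i\le w$. Shrink $\Omega$ about a point of $M\cap\Omega$ where the sum of these ranks is largest. The ranks are then constant on $M\cap\Omega$. After shrinking again, we can choose $J$ so that, on $M\cap\Omega$ and for each $w$, the vectors $X_pf$ with $p\in J$, $w_p\le w$, form a basis of the span of all $X_if$ with $w_i\le w$. Multiplying $f$ by an integer, we obtain (ii) and (iii). It remains to prove that $M$ is open in $\Sigma$.

Let $h$ be an expression divided by a power of the determinant in (ii), and suppose that $h=0$ on $M\cap\Omega$. Then $Y_ih$ has the same form, and it vanishes on $M\cap\Omega$ by the maximality of $k$. By induction, $h|_\Sigma$ vanishes to infinite order at every point of $M\cap\Omega$. This applies to $c_{ip}$ with $w_p>w_i$. By density, the conclusion also holds for every $P_\vp$ with $\supp\vp\subset(0,r_1)$.

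We can now compute blow-ups of $\Sigma$ at $z\in M\cap\Omega$, as is done at points of maximal degree in \cite{MV}. The vector $[Y_i,Y_{i'}](z)$ is tangent to $\Sigma$ and has no component of weight greater than $w_i+w_{i'}$. It is therefore a combination of those $Y_l(z)$ with $w_l\le w_i+w_{i'}$. Its component of weight $w_i+w_{i'}$ thus lies in $L_z$, and it equals $[X_i+C(z)X_i,X_{i'}+C(z)X_{i'}]$. Hence $L_z$ is a homogeneous subgroup.

Let $z_j\in M$, $z_j\to z$, and $r_j\to0$. Using flows in $\Sigma$, put
$$\Psi_j(a)=\delta_{1/r_j}\Bigl(z_j^{-1}\cdot\exp\Bigl(\sum_{i\notin J}r_j^{w_i}a_iY_i\Bigr)(z_j)\Bigr),\qquad a\in A.$$
The curve $t\mapsto\Psi_j(ta)$ starts at $0$ and has velocity
$$\sum_{i\notin J}a_i\Bigl(X_i+\sum_{p\in J}r_j^{w_i-w_p}\,c_{ip}\bigl(z_j\cdot\delta_{r_j}\Psi_j(ta)\bigr)X_p\Bigr).$$
The coefficients with $w_p\ne w_i$ tend to zero with all derivatives in $(t,a)$. For $w_p>w_i$ this is due to the vanishing to infinite order. Hence
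\begin{equation}\label{blow}
\Psi_j(a)\longrightarrow a+C(z)a\qquad\text{in }C^\infty_{\rm loc}(A).
\end{equation}
As the radii are arbitrary, the distance from $z_j$ to $\exp(\sum b_iY_i)(z_j)$ is comparable to $\rho(b)$ for small $b\in A$. It follows that $\delta_{1/r_j}(z_j^{-1}\Sigma)\to L_z$.

Let $\nu$ be a weak limit of $\mu_{z_j,r_j}$. It is supported in $L_z$. For large $j$, each given potential of $\mu_{z_j,r_j}$, composed with $\Psi_j$, vanishes to infinite order at $0$. By \eqref{blow}, $\nu$ is stationary at $0$ along $L_z$. Moving the centers $z_j$ gives the same conclusion at every point of $\supp\nu$. By Corollary \ref{rigid}, $\supp\nu=L_z$.

Finally suppose that $x_j\in\Sigma\setminus M$ and $x_j\to z$. Let $z_j\in M$ be an $N$-nearest point to $x_j$, at distance $r_j$. A subsequence of $\delta_{1/r_j}(z_j^{-1}x_j)$ converges to a point of $L_z$ at distance one from $\supp\nu$, a contradiction. So (i) holds in a smaller ball.
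\end{proof}

The computation \eqref{blow} applies to every pair which fits a pattern. We record two consequences. First, for $z\in M\cap\Omega$ the set $z^{-1}M$ is, near $0$, the graph of a smooth map $G_z:A\to A'$, and there is a Taylor expansion
\begin{equation}\label{taylor}
\delta_{1/t}G_z(\delta_ta)\sim C(z)a+\sum_{q\ge1}t^qg_q(z,a),
\end{equation}
where $g_q$ is smooth in $z$ and polynomial in $a$. Second, let $\sigma$ be the Euclidean surface measure on $M\cap\Omega$. By \eqref{taylor}, $s=\dim_HL_z$, and differentiation of $\mu$ with respect to $\sigma$ gives
\begin{equation}\label{theta}
\mu=\theta_N\,\sigma\ \text{ on }\Omega,\qquad\theta_N(z)=\frac{\omega(z)}{|\{a\in A:N(a+C(z)a)\le1\}|}.
\end{equation}
Here $\omega$ is a smooth positive function which does not depend on $N$. Once the manifold is given, this formula requires no smoothness of the norm.

\subsection{Curved pieces}

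We call $z\in M$ a \emph{flat point} if $M$ coincides near $z$ with a left coset of a homogeneous subgroup. Our aim is the following statement.

\begin{proposition}\label{flatdense}
For generic $N\in\cO$ and every $(N,\mu)\in\cU$, flat points are dense in $M$.
\end{proposition}

A perturbation of $N$ affects the mass of a small ball in two ways. It changes the ball, and it changes the density \eqref{theta}. To describe these effects, let $x\in M\cap\Omega$. For small $r$ the section $S(r)=M\cap\partial B_N(x,r)$ is a transversal intersection, by \eqref{taylor}. Define the sets of \emph{chords} and of \emph{tangents}
$$\Ch(r)=\{\pm x^{-1}y:y\in S(r)\},\qquad T(r)=\bigcup_{z\in S(r)}L_z\cap\Sph.$$
Each is the image of a fixed compact manifold under a smooth map depending smoothly on $r$. The next lemma finds a set of directions which is entered, at positive speed, by exactly one of these families.

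\begin{lemma}\label{contact}
Suppose that $(N,\mu)$ fits a pattern, and that $M\cap\Omega$ is nonempty and contains no flat point. Then there are $r_1>0$ and an open set $\Omega_1\subset\Omega$ meeting $M$ such that, for every $x\in M\cap\Omega_1$, some $u\in L_x$ with $N(u)=1$ has the following properties.

{\rm(a)} $x\cdot\delta_r(\pm u)\notin M$ for $0<r\le r_1$.

{\rm(b)} Let $\Gamma$ be a symmetric cone with $u$ in its interior. There are a compact interval $I\subset(0,\infty)$, as close to $0$ as we wish, and a function $h$ with $\rho h\in\cA$ and $\{h\ge0\}\subset\Gamma$, such that for $r\in I$:
\begin{itemize}
\item one of the families $\Ch(r)$, $T(r)$ never meets $\{h\ge0\}$;
\item along a smooth parametrization of the other family, $\partial_rh>0$ wherever $h\ge0$, while $\max h$ is negative at the left end of $I$ and positive at the right end.
\end{itemize}
\end{lemma}

\begin{proof}
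We may assume that $M\cap\Omega$ is connected. If $C$ is not constant on it, let $w$ be the least weight $w_i$ for which $Y_iC\not\equiv0$, and shrink $\Omega$ so that such a derivative is nowhere zero.

Not all $g_q$ in \eqref{taylor} vanish identically. Otherwise $M$ would have second order contact with $zL_z$ at each $z$. Its left translated tangent plane would then have zero derivative, and $M$ would locally be a coset. Let $\kappa$ be the least $q$ with $g_q\not\equiv0$. Choosing $a_*\in A$ outside a proper algebraic subset, we find $\Omega_1$ such that for all $x\in M\cap\Omega_1$,
$$g_\kappa(x,\pm a_*)\ne0,$$
and, if $C$ is not constant, $(Y_iC)(x)a_*\ne0$ for some $i$ with $w_i=w$. We also arrange that $a_*\notin V_1$, unless $A\subset V_1$.

Fix $x$, and let $\Sigma_x=\{l\in A:N(l+C(x)l)=1\}$. Let $l_*\in\Sigma_x$ be a positive dilate of $a_*$, and put $u=l_*+C(x)l_*$. Then (a) follows from \eqref{taylor}, with uniform $r_1$ if $\Omega_1$ is small.

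To the direction of a point $\delta_t(l+C(x)l+\xi)$, where $t>0$, $l\in\Sigma_x$ and $\xi\in A'$, we assign the coordinates $(l,\xi)$. Parametrize $S(r)$ by the first coordinate $b\in\Sigma_x$ of $x^{-1}z$. If $C$ is not constant, Taylor's formula along the flows of the $Y_i$ gives, on $T(r)$,
\begin{equation}\label{tang}
\xi=(C(z)-C(x))l=r^wD(b)l+O(r^{w+1}),\qquad D(b)=\sum_{i\notin J,\ w_i=w}b_i\,(Y_iC)(x).
\end{equation}
The set $\Ch(r)$ consists of two graphs over $\Sigma_x$. Applying \eqref{taylor} at $x$ to $x^{-1}y$, and at $y$ to $y^{-1}x$, we find that they are
\begin{equation}\label{chord}
\begin{split}
\xi&=r^\kappa g_\kappa(x,l)+O(r^{\kappa+1}),\\
\xi&=r^\kappa g_\kappa(x,l)+O(r^{\kappa+1})-r^wD(l)l+O(r^{w+1}).
\end{split}
\end{equation}
If $C$ is constant, the terms involving $w$ are absent and $\xi=0$ on $T(r)$. All these expansions can be differentiated. We distinguish two cases.

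If $C$ is constant, put $m=\kappa$, and choose a coordinate function $\eta$ on $A'$, up to sign, with $t_0=\eta(g_\kappa(x,l_*))>0$. We call $\Ch$ the \emph{active} family.

If $C$ is not constant, put $m=w$, and choose a coordinate function $\eta$ with
$$t_0=\max_{b\in\Sigma_x}\eta(D(b)l_*)>0.$$
Now $T$ is the active family. Since $\Sigma_x$ is symmetric, $t_0$ does not change when $\eta$ is replaced by $-\eta$. If $\kappa<w$, then $r^{-w}|\xi|\to\infty$ on $\Ch(r)$ for $l$ near $l_*$. If $\kappa\ge w$, the two limits of $r^{-w}\eta(\xi)$ on $\Ch(r)$ at $l=l_*$ differ by at most $t_0$, by \eqref{chord}. They cannot be $t_0$ and $-t_0$. We choose the sign of $\eta$ so that neither equals $t_0$.

In both cases let $r_*$ be small, and put
$$\tilde\xi=r_*^{-m}\xi,\qquad I=\{r:|(r/r_*)^m-1|\le\gamma\}.$$
In the variables $(l,\tilde\xi)$ and $r/r_*$, the active family converges in $C^1$ as $r_*\to0$. In the limit, $\tilde\xi$ is proportional to $(r/r_*)^m$ and is bounded by some $R$. If $\gamma>0$ is small, the other family stays away, as $r_*\to0$, from a neighborhood of the compact set
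$$Z=\{l=l_*,\ t_0\le\eta(\tilde\xi)\le(1+\gamma)t_0,\ |\tilde\xi|\le R\}.$$
Let $0\le\chi\le1$ be a smooth function of $l$, $\eta(\tilde\xi)$ and $|\tilde\xi|^2$ which equals $1$ near $Z$ and is supported in a sufficiently small neighborhood of $Z$. Define
$$h_0=\eta(\tilde\xi)-t_0-K|l-l_*|^2,\qquad h=\chi\,(h_0+1)-1.$$
Extend $h$ evenly to the opposite directions, and by $-1$ elsewhere. It is homogeneous of degree zero. Take $K$ large and then $r_*$ small. On the active family, the points where $h_0\ge0$ then lie in the interior of $\{\chi=1\}$. At these points $r\partial_rh=m\,\eta(\tilde\xi)+o(1)>0$. The assertions about the ends of $I$, and the inclusion $\{h\ge0\}\subset\Gamma$, follow from the definitions.

It remains to check that $\rho h\in\cA$. If $A\not\subset V_1$, then $\supp\chi$ misses $V_1$, because $l_*\notin V_1$. The same is true if $A\subset V_1$ and $\eta$ has weight greater than one, because $\eta(\tilde\xi)>0$ on $\supp\chi$. In the remaining case $h$ depends on the higher layers only through $|\tilde\xi|^2$, so its derivatives in those directions vanish on $V_1$.
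\end{proof}

\begin{proof}[Proof of Proposition \ref{flatdense}]
Suppose that $N_0$ has the sliding property, that $(N_0,\mu_0)\in\cU$, and that flat points are not dense in $M_0=\supp\mu_0$. By Proposition \ref{pieces} we may apply Lemma \ref{contact}, which gives $\Omega_1$ and $r_1$. Apply Proposition \ref{pieces} again, with these data. We obtain a pattern with ball $\Omega'\subset\Omega_1$ and test functions supported in some interval $(r_0,r_1)$, $r_0>0$.

Pick $x_0\in M_0\cap\Omega'$, with the direction $u$ of Lemma \ref{contact}. By (a), we may shrink $\Omega'$ and choose a closed symmetric cone $\Gamma$, with $u$ in its interior, so that $(N_0,\mu_0)$ satisfies
\begin{equation}\label{avoid}
x^{-1}M\ \text{ misses }\ \Gamma\cap\{r_0\le N\le r_1\}\qquad\text{for all }x\in\overline{\Omega'}.
\end{equation}
Choose $h$ and $I$ as in (b), with $B_{N_0}(x_0,2\max I)\subset\Omega'$.

Let $\cX$ be the set of pairs, with norm in $\cO$, which fit this pattern. Condition \eqref{avoid} is open. The conditions in (b) are stable under $C^3$-small changes of the norm and of the manifold, and under small changes of the center. Choose a closed neighborhood $\cW$ of $(N_0,\mu_0)$ in $\cX$ so small that all these conditions hold with a uniform margin. Since there are countably many patterns, by Lemma \ref{baire} it suffices to show that $\pi(\cW)$ has empty interior.

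Suppose that $N$ is an interior point. For some $q\geq 3$, the set $\pi(\cW)$ contains $N+\psi$ for all $\psi\in\cA$ which are small in $C^q(\Sph)$. Put
$$N'=N+t\rho\,(h_+)^{q+1},$$
with $t>0$ small. Approximate $\lambda\mapsto(\lambda_+)^{q+1}$ in $C^q$ by smooth nonnegative functions $\beta_j$ vanishing on $(-\infty,0]$. There are pairs $(N+t\rho\beta_j(h),\mu_j)\in\cW$. After passing to a subsequence, $\mu_j$ converges to a measure $\mu$ with $\mu(B_{N'}(x,r))=r^s$ on its support $M$.

By \eqref{avoid}, the potentials of $\mu_j$ which occur in the pattern are unchanged on $\Omega'$ if we compute them with the fixed smooth norm $N$. They therefore converge in $C^\infty$. Consequently $M\cap\Omega'$ is a $C^\infty$ manifold satisfying (i)--(iii), although $N'$ is only finitely differentiable. Choose $x\in M$ close to $x_0$. Then (b) holds for $N$, $M$ and $x$.

The function
$$F(r)=\int_{B_N(x,r)}\theta_N\,d\sigma-r^s$$
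is of class $C^\infty$ on $I$, because $\theta_N$ is smooth and the spheres meet $M$ transversally. By \eqref{theta} we have $\mu=\theta_{N'}\sigma$, and so $F=F_1-F_2$, where
$$F_1(r)=\int_{B_N(x,r)\setminus B_{N'}(x,r)}\theta_N\,d\sigma,\qquad F_2(r)=\int_{B_{N'}(x,r)}(\theta_{N'}-\theta_N)\,d\sigma.$$
Note that $\theta_{N'}(z)\ge\theta_N(z)$, with equality when $L_z$ misses $\{h>0\}$.

Let $r_c$ be the first radius in $I$ at which the active family meets $\{h\ge0\}$. Its distance from the ends of $I$ is bounded below independently of $t$. By (b), the maximum of $h$ on this family is at least $c(r-r_c)$ for $r$ slightly greater than $r_c$. In what follows $r$ is near $r_c$, and the positive constants $c,C$ may depend on all the data.

If $\Ch$ is active, then $\theta_{N'}=\theta_N$ on the sections $S(r')$, $r'\in I$, so $F_2$ is constant. Also $F_1(r)=0$ for $r\le r_c$. For $r>r_c$ there is $y\in S(r)$ with $N'(x^{-1}y)\ge r+c(r-r_c)^{q+1}$. By transversality, the domain of integration in $F_1(r)$ contains a Euclidean ball of $M$ of radius $c(r-r_c)^{q+1}$. Thus $F_1(r)\ge c(r-r_c)^C$.

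If $T$ is active, then $B_N(x,r)\cap M=B_{N'}(x,r)\cap M$. So $F_1=0$, and $F_2$ is constant for $r\le r_c$. For $r>r_c$ there is $z\in S((r+r_c)/2)$ such that $h\ge c(r-r_c)$ at a point of $L_z$. By \eqref{theta}, $\theta_{N'}-\theta_N\ge c(r-r_c)^C$ on a Euclidean ball of $M$ of radius $c(r-r_c)$ about $z$. Thus $F_2(r)-F_2(r_c)\ge c(r-r_c)^C$.

In either case $F$ is constant to the left of $r_c$, while $|F(r)-F(r_c)|\ge c(r-r_c)^C$ to the right. No $C^\infty$ function behaves in this way.
\end{proof}

\section{Flat pieces and the proof of the main theorem}\label{sec:proof}

It remains to exclude supports assembled from pieces of different cosets.

\begin{lemma}\label{extend}
Let $N$ have the sliding property, and let $(N,\mu)\in\cU$. Suppose that $M$ coincides near $0$ with a homogeneous subgroup $L$. Suppose also that at every $x\in M$ the measure $\mu$ is lacunary along some homogeneous subgroup $H_x$ with $\dim_HH_x=s$. Then $\mu$ is flat.
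\end{lemma}

\begin{proof}
Note that $\dim_HL=s$. Let $W$ be the interior of $M\cap L$ relative to $L$. If $W=L$, then $\mu$ is flat by Lemma \ref{mass}. Otherwise apply Lemma \ref{half} to $L\setminus W$. The resulting point lies in $\overline W\setminus W\subset M$, and we translate it to the origin. Let $\nu$ be a blow-up of $\mu$ at $0$. Its support contains the half-space $\{\ell>0\}$ of $L$. By Corollary \ref{nodir},
\begin{equation}\label{only}
\text{$\nu$ is not stationary at $0$ along any $v\notin L$.}
\end{equation}
In particular, $L$ is the only homogeneous subgroup of Hausdorff dimension $s$ along which $\mu$ can be stationary at $0$.

We claim that $M\subset L$ near $0$. By Lemma \ref{mass} this gives $0\in W$, which is the desired contradiction.

Suppose that $x_j\in M\setminus L$ and $x_j\to0$, and write $H_j=H_{x_j}$. The measure $\mu$ is stationary at $0$ along every limit of the $H_j$, so $H_j\to L$. Hence, for large $j$, the coset $x_jH_j$ meets the orthogonal complement $L^\perp$ at a point $p_j$, and $p_j\to0$. By lacunarity, for each $\vp$ there is a neighborhood of $0$ in which
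\begin{equation}\label{virtual}
P_\vp=0\ \text{ on }x_jH_j\qquad\text{for all large }j.
\end{equation}
After passing to a subsequence there are two cases.

\emph{Case 1: $p_j=0$ for all $j$.} Then $x_jH_j=H_j\ne L$. By \eqref{virtual}, each weighted homogeneous term of the Taylor series of each $P_\vp$ at $0$ vanishes on $H_j$ for all large $j$. The polynomials with this property form an ideal, which is finitely generated. Hence they all vanish on one and the same $H_j$. So $\mu$ is stationary at $0$ along $H_j\ne L$, which is impossible.

\emph{Case 2: $p_j\neq0$ and $\delta_{1/\rho(p_j)}p_j\to v\in L^\perp\cap\Sph$.} Let $\mathcal I$ be the space of smooth germs at $0$ which vanish at $p_j$ for all large $j$. By \eqref{virtual} it contains every $P_\vp$. If the Taylor series of $f\in\mathcal I$ has lowest weighted homogeneous term $f_d$, of degree $d$, then
$$f_d(v)=\lim_{j\to\infty}\rho(p_j)^{-d}f(p_j)=0.$$
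Fix $q$, and let $\mathcal I_q$ be the finite dimensional space of Taylor polynomials of weighted degree at most $q$ of elements of $\mathcal I$. Choose a basis of $\mathcal I_q$ whose lowest terms are linearly independent. As $r\to0$, the spaces $\{f\circ\delta_r:f\in\mathcal I_q\}$ converge to the span of these lowest terms. Every polynomial in that span vanishes on the curve $\tau\mapsto\delta_\tau v$.

Each potential of $\mu_{0,r}$ has the form $f\circ\delta_r$ with $f\in\mathcal I$. Passing to the limit, we see that the Taylor polynomial of weighted degree $q$ of each potential of $\nu$ vanishes on this curve. As $q$ is arbitrary, $\nu$ is stationary at $0$ along $v$. This contradicts \eqref{only}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cX$ be the set of pairs $(N,\mu)\in\cU$, with $N\in\cO$, such that
\begin{itemize}
\item $M$ coincides with a homogeneous subgroup in the open Euclidean unit ball;
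\item at every point of $M$, the measure $\mu$ is stationary along some homogeneous subgroup of Hausdorff dimension $s$.
\end{itemize}
The homogeneous subgroups of a given Hausdorff dimension form a compact set, so $\cX$ is closed in $\pi^{-1}(\cO)$. Let $\cY\subset\cX$ be the open subset on which $\mu$ is not flat, and let $\cW\subset\cY$ be closed in $\cX$.

If $\pi(\cW)$ had nonempty interior, then by Proposition \ref{slide} that interior would contain a norm $N$ with the sliding property. Lemma \ref{transfer} would give a pair $(N,\mu)\in\cW$ which satisfies the second condition with ``lacunary'' in place of ``stationary''. By Lemma \ref{extend}, $\mu$ would be flat, a contradiction. Thus $\pi(\cY)$ is meagre, by Lemma \ref{baire}.

Now let $N\in\cO\setminus\pi(\cY)$ satisfy the conclusion of Proposition \ref{flatdense}, and let $\mu$ be $s$-uniform for $N$. Flat points are dense in $M$. After a translation, a dilation and multiplication by a constant, $(N,\mu)\in\cU$ and the first condition above holds. At a flat point, the potentials vanish on an open piece of a coset of Hausdorff dimension $s$. So the second condition holds at all flat points, and by compactness at all points of $M$. Hence $(N,\mu)\in\cX\setminus\cY$, and $\mu$ is flat.

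By Lemma \ref{norms}, the sets $\cO$ cover a dense subset of $\cN$. Baire's theorem shows that the norms with only flat uniform measures are dense in $\cN$. Finally, the non-flat pairs form an open, hence $F_\sigma$, subset of $\cU$. Its image under the proper map $\pi$ is an $F_\sigma$ set, and the norms in question form its complement.
\end{proof}

\section{Examples and discussion}\label{sec:discussion}

The last paragraph of the proof applies equally to the space of all homogeneous norms with the topology of locally uniform convergence. Since smooth norms are dense among all norms on $\R^n$, we obtain the following statement, in the topology used in \cite{Mou} and \cite{ABS}.

\begin{corollary}
The norms on $\R^n$ for which every uniform measure is a multiple of Lebesgue measure on an affine subspace form a dense $G_\delta$ subset of the space of all norms.
\end{corollary}

The exceptional set in Theorem \ref{main} cannot be removed. It contains the Euclidean norm on $\R^n$ for $n\ge4$, by \cite{KoP}, and the Kor\'anyi norm on $\hn$ for $n\ge4$, by \cite[Section 4]{CT}. Theorem \ref{main} shows that a single arbitrarily small smooth perturbation of either norm destroys all non-flat uniform measures and creates no new ones. In this sense the cones of Kowalski--Preiss and Nimer are unstable features of special metrics.

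Our argument does not decide whether a given norm is exceptional. Nor does it apply to the Carnot--Carath\'eodory metric on $\hn$, which is not smooth away from the diagonal. We close with two questions.

\begin{question}
Does the set of norms in Theorem \ref{main} contain a dense open subset of $\cN$?
\end{question}

\begin{question}
Does Marstrand's theorem hold for every $N\in\cN$, in every Carnot group?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABS} N. Alon, M. Buci\'c and L. Sauermann, Unit and distinct distances in typical norms, \emph{Geom. Funct. Anal.} 35 (2025).

\bibitem{AM} G. Antonelli and A. Merlo, On rectifiable measures in Carnot groups: Marstrand--Mattila rectifiability criterion, \emph{J. Funct. Anal.} 283 (2022).

\bibitem{Bom} J. Boman, A local vanishing theorem for distributions, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 315 (1992), 1231--1234.

\bibitem{BQ} J. Boman and E. T. Quinto, Support theorems for real-analytic Radon transforms, \emph{Duke Math. J.} 55 (1987), 943--948.

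\bibitem{Bon} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), 277--304.

\bibitem{CMT} V. Chousionis, V. Magnani and J. T. Tyson, On uniform measures in the Heisenberg group, \emph{Adv. Math.} 363 (2020).

\bibitem{CT} V. Chousionis and J. T. Tyson, Marstrand's density theorem in the Heisenberg group, \emph{Bull. Lond. Math. Soc.} 47 (2015), 771--788.

\bibitem{DL} C. De Lellis, \emph{Rectifiable Sets, Densities and Tangent Measures}, European Mathematical Society, 2008.

\bibitem{DM} G. Del Nin and A. Merlo, Marstrand's density theorem for arbitrary norms in the plane, arXiv:2508.15400.

\bibitem{HS} W. Hebisch and A. Sikora, A smooth subadditive homogeneous norm on a homogeneous group, \emph{Studia Math.} 96 (1990), 231--236.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, second edition, Springer, 1990.

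\bibitem{KiP} B. Kirchheim and D. Preiss, Uniformly distributed measures in Euclidean spaces, \emph{Math. Scand.} 90 (2002), 152--160.

\bibitem{KoP} O. Kowalski and D. Preiss, Besicovitch-type properties of measures and submanifolds, \emph{J. Reine Angew. Math.} 379 (1987), 115--151.

\bibitem{Lor} A. Lorent, Rectifiability of measures with locally uniform cube density, \emph{Proc. London Math. Soc.} 86 (2003), 153--249.

\bibitem{MV} V. Magnani and D. Vittone, An intrinsic measure for submanifolds in stratified groups, \emph{J. Reine Angew. Math.} 619 (2008), 203--232.

\bibitem{Mar} J. M. Marstrand, The $(\varphi,s)$ regular subsets of $n$-space, \emph{Trans. Amer. Math. Soc.} 113 (1964), 369--392.

\bibitem{Mou} J. Matou\v{s}ek, The number of unit distances is almost linear for most norms, \emph{Adv. Math.} 226 (2011), 2618--2628.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

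\bibitem{Me1} A. Merlo, Geometry of $1$-codimensional measures in Heisenberg groups, \emph{Invent. Math.} 227 (2022), 27--148.

\bibitem{Me2} A. Merlo, Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups, \emph{Anal. PDE} 16 (2023).

\bibitem{MMP} A. Merlo, M. Mourgoglou and C. Puliatti, On the density problem in the parabolic space, arXiv:2211.04222.

\bibitem{Nim} A. D. Nimer, Conical $3$-uniform measures: a family of new examples and characterizations, \emph{J. Differential Geom.} 121 (2022).

\bibitem{Pre} D. Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987), 537--643.

\end{thebibliography}

\end{document}
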